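\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\e}[1]{\mathbf{E}_{#1}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{ABCthm}{Theorem}
\renewcommand{\theABCthm}{\Alph{ABCthm}}
\newtheorem*{quest}{Question}
\theoremstyle{definition}
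\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}

\begin{document}

\title{Picard groups and the $(-1)$-stem in chromatic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Descent computations of Picard groups rest on a comparison between the Picard spectrum of an $\e{\infty}$-ring and the ring itself, which holds only in a stable range. We show that $K(n)$-locally a comparison survives outside this range, up to a finite error. At every height and prime, and after extension of scalars, Rezk's logarithm maps the exotic Picard group $\kappa_n$ onto the torsion in $\pi_{-1}L_{K(n)}S^0$ with finite kernel. In particular, the order of this torsion divides that of $\kappa_n$. For any action of a finite group $G$ on Morava $E$-theory, we prove that the $K(n)$-local Picard group of $E^{hG}$ is finite if $\pi_{-1}E^{hG}$ is finite, and uncountable otherwise. As an application, we answer a question of Mathew and Stojanoska: $\Pic(E^{BG})$ is $\Z/2$ whenever $BG$ has even Morava $K$-theories, but it can be larger at every height, and it can be uncountable.
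\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Hopkins, Mahowald and Sadofsky \cite{HMS94}, Picard groups have been among the basic invariants of chromatic homotopy theory. The Picard group of the $K(n)$-local category maps to an algebraic Picard group, which has been computed by Barthel, Schlank, Stapleton and Weinstein \cite{BSSW}. The kernel $\kappa_n$, the group of \emph{exotic} invertible spectra, is much less well understood. It vanishes when $p$ is large with respect to $n$, it is known at heights one and two \cite{HMS94,GHMR,BBGHPS}, and it has been bounded at height $p-1$ \cite{BLLLSZ}.

The principal method is descent, in the form developed by Mathew and Stojanoska \cite{MS} for topological modular forms. Its key input is a natural equivalence
\begin{equation}\label{stable}
\tau_{[m,2m-1]}\gl_1R\simeq\tau_{[m,2m-1]}R\qquad(m\geq2)
\end{equation}
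for $\e{\infty}$-rings $R$ \cite[\S5.2]{MS}. It identifies part of the spectral sequence for $\Pic(R)$ with part of the one for $\pi_{-1}R$. Heard, Mathew and Stojanoska \cite{HMS17} extended the range to $[m,pm-1]$ for $p$-local rings. Beyond that range the differentials really do differ, and the general formulas in \cite{MS,HMS17} describe only the first one that does. Our goal is to show that the two abutments are nonetheless closely related at all heights.

For a perfect field $k$ of characteristic $p$, let $S_k$ be the $K(n)$-localization of the spherical Witt vectors of $k$. Let $\kappa_n(k)$ be the group of invertible $K(n)$-local $S_k$-modules with trivial Morava module, so that $\kappa_n(\F_p)=\kappa_n$. Let $T_n$ be the torsion subgroup of $\pi_{-1}L_{K(n)}S^0$.

\begin{ABCthm}\label{A}
Let $p$ be any prime and $n\geq1$. Let $K$ be an algebraically closed field of infinite transcendence degree over $\F_p$. Rezk's logarithm induces an exact sequence
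\[0\to N_n\to\kappa_n(K)\to T_n\otimes W(K)\to0\]
with $N_n$ finite. For every $r\geq1$, the group $\kappa_n(\F_{p^r})$ is the subgroup of $\kappa_n(K)$ fixed by the $r$-th power of Frobenius, and
\[|\kappa_n(\F_{p^r})|=c_r\,|T_n|^r\]
for some divisor $c_r$ of $|N_n|$. In particular, $|T_n|$ divides $|\kappa_n|$.
\end{ABCthm}

The proof uses the recent finiteness theorem for the cohomology of the Morava stabilizer group \cite{OAI}, which is not needed for our other results. We do not determine $T_n$ or $N_n$. The latter can be nonzero: at $p=2$ one has $T_1=0$ and $\kappa_1=\Z/2$.

Next, let $E$ be a Lubin--Tate spectrum of height $n$ with finite residue field. Hopkins asked whether the Picard group of $E^{hG}$ is generated by the suspension when $G$ is a finite subgroup of the stabilizer group. This holds at height $p-1$ \cite{HMS17} and for $G=C_2$ \cite{HLS}, and it fails for $C_4$ at height two \cite{BBHS}. These results come from complete computations of spectral sequences. The following criterion requires no such computation, and the action need not be faithful.

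\begin{ABCthm}\label{B}
Let a finite group $G$ act on the $\e{\infty}$-ring $E$. If $\pi_{-1}E^{hG}$ is finite, then the Picard group of $K(n)$-local $E^{hG}$-modules is finite. Otherwise it is uncountable. The same holds for the Picard group of all $E^{hG}$-modules if the action is faithful, or if $G$ is a $p$-group acting trivially.
\end{ABCthm}

For the trivial action, $E^{hG}$ is the cochain algebra $E^{BG}$. Mathew and Stojanoska showed that $\Pic(E^{BG})=\Z/2$ when $G$ has an abelian Sylow $p$-subgroup, and raised the general case \cite[\S4.2]{MS}.

\begin{quest}[Mathew--Stojanoska]
Is there a finite group $G$ with $\Pic(E^{BG})\neq\Z/2$, either at height one or at greater heights?
\end{quest}

The answer is tied to the evenness conjecture of Hopkins, Kuhn and Ravenel. That conjecture holds for many groups, including the symmetric groups \cite{HKR}, but it fails at height two for certain $p$-groups with $p$ odd \cite{Kriz,KrizLee}.

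\begin{ABCthm}\label{Cthm}
Let $G$ be a finite group.
\begin{enumerate}
\item If $K(m)^*(BG)$ is even for all $m$, then $\Pic(E^{BG})=\Z/2$ at every height.
\item If $G$ is a $p$-group and $K(m)^*(BG)$ is not even, then at each height $n>m$ there is an $r$ such that $\Pic(E^{BG^r})$ is uncountable.
\end{enumerate}
Thus a $p$-group has even Morava $K$-theories if and only if $\Pic(E^{BG^r})=\Z/2$ for all $r$ and all heights.
\end{ABCthm}

Write $\Tw(G)=[BG,BGL_1E]$ for the group of twists of $E$ over $BG$, and $\Tw^0(G)$ for the subgroup of twists that are trivial on every abelian subgroup.

\begin{ABCthm}\label{D}
For every finite group $G$ we have $\Pic(E^{BG})\subset\Z/2\times\Tw^0(G)$, with equality if $G$ is a $p$-group. Moreover:
\begin{enumerate}
\item $\Pic(E^{BG})$ is finite if $n\leq2$.
\item If $G$ is a $p$-group, then $\Pic((KU_p^\wedge)^{BG})\cong\Z/2\times B_0(G)$, where $B_0(G)$ is the Bogomolov multiplier.
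\item For every $n$ and $p$, after a finite extension of the residue field of $E$, there is a group $G$ of order $p^{n+12}$ with $\Pic(E^{BG})\neq\Z/2$.
\end{enumerate}
\end{ABCthm}

Theorems~\ref{A} and~\ref{B} have a common source. Rezk's logarithm $\gl_1R\to R$ \cite{Rezk}, which Clausen \cite{Clausen} applied to the Picard spectrum at height one, is in general far from an equivalence. However, its derivative is the identity. For the sphere, this makes the logarithm an \'etale isogeny on each term of the descent spectral sequence, and we count fixed points of Frobenius as in Lang's theorem. For finite groups, it shows that deformations of the unit module are unobstructed, so that every class in $\pi_{-1}$ is tangent to a formal curve of invertible modules. The other half of Theorem~\ref{B} is modeled on the classical proofs of finite determinacy.

\subsection*{Conventions}
We write $\Pic(R)$ for the Picard group of all $R$-modules and $\Pic_{K(n)}(R)$ for that of $K(n)$-local $R$-modules. The cofiber of a self-map $f$ of $M$ is $M/f$. A graded group is \emph{even} if it vanishes in odd degrees. The maximal ideal of $E_0$ is $\fm$, the Teichm\"uller lift of $b$ is $[b]$, and $\varphi$ is the Frobenius.

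\part{Tools}

\section{The logarithm}

In this section we record the two forms in which we will use that the derivative of the logarithm is the identity.

\subsection{Rezk's formula}
The Bousfield--Kuhn functor $\Phi$, from pointed spaces to $K(n)$-local spectra, comes with a natural equivalence $\Phi\Omega^\infty\simeq L_{K(n)}$. Let $A$ be a $K(n)$-local $\e{\infty}$-ring. Subtracting $1$ identifies $\Omega^\infty\tau_{\geq1}\gl_1A$ with $\Omega^\infty\tau_{\geq1}A$, and so gives a natural map
\[\log\colon\gl_1A\to L_{K(n)}\gl_1A\simeq A.\]
For $t>0$ it induces an endomorphism $\ell$ of $\pi_tA$. When $A$ is a Lubin--Tate spectrum over a perfect field, \cite[Theorem 1.11]{Rezk} applied to $S^t$ gives
\begin{equation}\label{rezk}
\ell(y)=y+\sum_{j=1}^n(-1)^jp^{j(j-3)/2}\sum_{|H|=p^j}\psi_H(y).
\end{equation}
Here $H$ runs over subgroups of $(\Z/p)^n$. The $\psi_H$ are Ando's power operations, which are ring homomorphisms into a faithfully flat extension of $A_*$ and satisfy $\psi_H[b]=[b]^{|H|}$.

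\subsection{Power series}
Let $A[t]/t^m$ be the tensor product of $A$ with the suspension spectrum of the pointed monoid $\{0,1,t,\dots,t^{m-1}\}$, and let $A[[t]]=\varprojlim A[t]/t^m$. Put
\[w_m=\fib\big(\gl_1(A[t]/t^m)\to\gl_1A\big),\qquad w_\infty=\fib\big(\gl_1A[[t]]\to\gl_1A\big).\]
The following statement may be known to experts.

\begin{proposition}\label{smooth}
For a $K(n)$-local $\e{\infty}$-ring $A$, there is a natural equivalence of towers of spectra $w_m\simeq\tau_{\geq0}(tA[t]/t^m)$. In particular, $w_\infty\to w_2$ has a section that is natural in $A$.
\end{proposition}

\begin{proof}
We claim that $w_m\to L_{K(n)}w_m$ is an isomorphism on $\pi_i$ for $i\geq0$. The ring $A[t]/t^2$ is a trivial square-zero extension, so $w_2\simeq\tau_{\geq0}A$ as in \cite[\S6.5]{MS}. This gives the claim for $m=2$.

The map $t\mapsto t^m$ identifies $A[t]/t^2$ with the pullback of $A\to A[t]/t^m\leftarrow A[t]/t^{m+1}$. As $w_{m+1}\to w_m$ is onto on $\pi_0$, we get a fiber sequence of spectra $w_2\to w_{m+1}\to w_m$. The claim follows by induction and the five lemma.

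Finally, $\Omega^\infty w_m\simeq\Omega^\infty(tA[t]/t^m)$ as towers of pointed spaces. Applying $\Phi$ identifies the tower $L_{K(n)}w_m$ with $tA[t]/t^m$.
\end{proof}

\part{Comparison theorems}

\section{The $K(n)$-local sphere}

In this section $E$ is attached to the Honda formal group over $\F_{p^n}$, and $\G$ is the extended stabilizer group. All cohomology of $\G$ is continuous. We fix $K$ as in Theorem~\ref{A}.

\subsection{Two spectral sequences}
For a perfect field $k$, put $E_k^s=L_{K(n)}(E^{\otimes(s+1)}\otimes S_k)$ and $E_k=E_k^0$. Then $\pi_tE_k=\varprojlim_j(E_t/\fm^j\otimes W(k))$, and $\pi_tE_k^\bullet$ is the complex of continuous cochains on $\G$ with values in $\pi_tE_k$. Define
\[\fg(k)=\Tot\,\tau_{\geq2}\gl_1E_k^\bullet,\qquad\fa(k)=\Tot\,\tau_{\geq2}E_k^\bullet.\]
We have a map $\log\colon\fg(k)\to\fa(k)$ and, separately, an equivalence of spaces $\Omega^\infty\fg(k)\simeq\Omega^\infty\fa(k)$. Both are natural in $k$. The two Bousfield--Kan spectral sequences have the same $E_2$-term, namely $H^s(\G,\pi_tE_k)$ for $t\geq2$.

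The coefficient theorem of \cite[\S1.2]{OAI} states that $H^s(\G,E_t/p)$ is finite for all $s$ and $t$. For $t\neq0$, the action of the central subgroup $\Z_p^\times$ shows that $H^s(\G,E_t)$ is killed by a power of $p$. Hence it is finite as well.

\begin{lemma}\label{E2}
For $t\neq0$ we have $H^s(\G,\pi_tE_k)=H^s(\G,E_t)\otimes W(k)$. Both spectral sequences converge strongly, and from some page on they have finitely many nonzero terms in each stem. Consequently $\pi_i\fa(\F_p)$ is finite and $\pi_i\fa(k)=\pi_i\fa(\F_p)\otimes W(k)$.
\end{lemma}

\begin{proof}
The tower $H^s(\G,E_t/\fm^j)$ consists of finite groups and has a finite limit, so it is pro-constant. Tensoring with the flat $\Z_p$-module $W(k)$ and passing to the limit gives the first assertion.

By the Hopkins--Ravenel theorem, $S_k\to E_k$ is descendable in the $K(n)$-local category \cite[Proposition 10.10]{Galois}. So there is an $r$ such that the spectral sequence of $E_k^\bullet$ has $E_r^{s,*}=0$ for $s\gg0$. The term $E_r^{s,t}$ depends only on the truncation $\tau_{[t-r,t+r]}$ of the cosimplicial spectrum. By \eqref{stable}, it is therefore the same for $E_k^\bullet$ and for our two cosimplicial spectra once $t>3r$. This proves the second assertion, and the last follows by flatness.
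\end{proof}

\begin{lemma}\label{identify}
We have $\pi_{-1}\fg(k)=\kappa_n(k)$ and $\pi_{-1}\fa(\F_p)=T_n$.
\end{lemma}

\begin{proof}
The ring $H^0(\G,E_0/p)$ is a finite domain. It is thus a Galois-invariant subring of $\F_{p^n}$ on which the Galois group acts trivially, so it is $\F_p$. It follows that $H^0(\G,E_0)=\Z_p$ and that $H^1(\G,E_0)$ is torsion-free. The tower of finite groups $H^0(\G,E_0/\fm^j)$ is then pro-isomorphic to $\Z/p^j$, which gives $H^0(\G,\pi_0E_k)=W(k)$.

By descent, $\Pic_{K(n)}(S_k)$ is $\pi_0$ of the totalization of the $K(n)$-local Picard spectra of the $E_k^\bullet$. The modules with trivial Morava module are those that vanish in the totalization of the $1$-truncations. This gives an exact sequence
\[(\pi_0S_k)^\times\to W(k)^\times\to\pi_{-1}\fg(k)\to\kappa_n(k)\to0,\]
whose first map is onto. In the same way, $\pi_{-1}\fa(\F_p)$ is the kernel of $\pi_{-1}L_{K(n)}S^0\to H^1(\G,E_0)$. This kernel is finite and the target is torsion-free, so the kernel is $T_n$.
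\end{proof}

\subsection{The logarithm is an isogeny}

\begin{lemma}\label{etale}
For $t\geq2$, the endomorphism $\ell$ of $H^s(\G,\pi_tE_K)$ is onto and has finite kernel.
\end{lemma}

\begin{proof}
Evaluation at a point of $\G^s$ is an $\e{\infty}$-map $E_K^s\to E_K$, so $\ell$ acts pointwise on cochains. The ring $E_K$ is a finite product of Lubin--Tate spectra over $K$. For a cochain $y$ with values in $E_t$, formula \eqref{rezk} therefore gives
\[\ell([b]y)=\sum_{j=0}^n[b]^{p^j}\theta_j(y)\qquad(b\in K),\]
where the $\theta_j(y)$ do not depend on $b$, and $\theta_0(y)=y$.

Choose $b_0,\dots,b_n\in K$ linearly independent over $\F_p$. The Moore matrix $([b_i]^{p^j})$ is invertible over $W(K)$. Hence $\theta_j(y)$ is a fixed $W(K)$-linear combination of the $\ell([b_i]y)$. In particular, $\theta_j$ is a map of cochain complexes, and it induces $\theta_j\colon M\to M\otimes W(K)$ for $M=H^s(\G,E_t)$. Since $M$ is finite, additivity gives $\ell(y\otimes\lambda)=\sum_j\varphi^j(\lambda)\theta_j(y)$ for all $\lambda\in W(K)$.

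On each quotient $(p^iM/p^{i+1}M)\otimes K\cong K^d$, the map $\ell$ is thus an additive polynomial map whose derivative is the identity. An \'etale endomorphism of $\G_a^d$ is onto and has finite kernel.
\end{proof}

\begin{proposition}\label{isogeny}
For every $i$, the map $\log\colon\pi_i\fg(K)\to\pi_i\fa(K)$ is onto and has finite kernel.
\end{proposition}

\begin{proof}
By Lemma~\ref{etale}, $\log$ is an isomorphism on $E_2$-terms modulo the Serre class of finite groups. The same then holds on every page, and by Lemma~\ref{E2} on the abutments.

It remains to show that the finite cokernel is zero. Fix $x\in\pi_i\fa(\F_p)$, and let $J\subset W(K)$ be the group of those $\lambda$ for which $x\otimes\lambda$ is a logarithm. It has finite index, is stable under $\mathrm{Aut}(K)$, and contains $p^aW(K)$ for some $a$.

By the pigeonhole principle, $J$ contains $[b]-[b']$ for some algebraically independent pair $b,b'$. It therefore does so for every such pair. The differences $b-b'$ include all transcendental elements of $K$, and these generate $K$ additively. So $J+pW(K)=W(K)$, and hence $J=W(K)$.
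\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The exact sequence is the case $i=-1$ of Proposition~\ref{isogeny}, by Lemmas~\ref{E2} and~\ref{identify}.

Put $\sigma=\varphi^r$ and $q=p^r$. The sequence
\[0\to W(\F_q)\to W(K)\xrightarrow{\sigma-1}W(K)\to0\]
is split exact over $\Z_p$. Checking on homotopy groups in each cosimplicial degree, we see that $\fg(\F_q)$ is the fiber of $\sigma-1$ on $\fg(K)$.

Let $\Pi_i=\pi_i\fg(K)$, and let $N^{(i)}\subset\Pi_i$ be the kernel of $\log$. The snake lemma gives an exact sequence
\[0\to(N^{(i)})^\sigma\to\Pi_i^\sigma\to(\pi_i\fa(K))^\sigma\to(N^{(i)})_\sigma\to(\Pi_i)_\sigma\to0.\]
The invariants and coinvariants of the finite group $N^{(i)}$ have the same order, so
\begin{equation}\label{count}
|\Pi_i^\sigma|=|(\pi_i\fa(K))^\sigma|\cdot|(\Pi_i)_\sigma|.
\end{equation}
For $i=0$, the groups $\Pi_0$ and $\pi_0\fa(K)$ are isomorphic as $\sigma$-sets, so \eqref{count} forces $(\Pi_0)_\sigma=0$. Therefore $\kappa_n(\F_q)=\Pi_{-1}^\sigma$. Now \eqref{count} for $i=-1$ gives the stated order, with $c_r=|(\Pi_{-1})_\sigma|$. This is the order of a quotient of $N_n$.
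\end{proof}

\section{Actions of finite groups}

From now on $E$ has an arbitrary finite residue field. Let a finite group $G$ act on $E$, and put
\[R=E^{hG},\qquad\C=\Mod(E)^{hG}.\]
We write $\one$ for the unit of $\C$ and $\Gamma\colon\C\to\Mod(R)$ for homotopy fixed points. We will prove the dichotomy of Theorem~\ref{B} for $\Pic(\C)$, and show that $\Pic_{K(n)}(R)$ has finite index in it.

\subsection{A system of parameters}
By the Goerss--Hopkins--Miller theorem, the action is a homomorphism to the discrete group $\mathrm{Aut}(E)$. Let $G_0$ be its kernel and $\overline G$ its image. The extension $E^{h\overline G}\to E$ is faithful Galois, so $E^{t\overline G}=0$; see \cite[\S6]{MM} and \cite[\S3]{HMS17}.

\begin{construction}
We construct an $\e{2}$-map $P=S^0[t_1,\dots,t_n]\to E^{h\overline G}\to R$ such that the images $f_l$ of the $t_l$ form a system of parameters in $E_0$.

The $\e{2}$-ring $S^0[t]$ has only even cells, so every $g\in E_0$ is the image of $t$ under an $\e{2}$-map $S^0[t]\to E$ \cite[\S3]{ABM}. The composite
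\[S^0[t]\to S^0[t]^{\otimes\overline G}\to E^{\otimes\overline G}\to E,\]
where the first map comes from the diagonal of $\Z_{\geq0}$, is an equivariant $\e{2}$-map. It sends $t$ to the norm $\prod_{\gamma\in\overline G}\gamma g$.

Inductively, choose $g_l\in\fm$ outside the minimal primes of $(f_1,\dots,f_{l-1})$. These primes are permuted by $\overline G$, so the norm $f_l$ of $g_l$ avoids them too. Finally, multiply the $n$ resulting maps.
\end{construction}

Let $(t)^j\subset P$ be the sum of the monomials of degree at least $j$; it is a perfect $P$-module. Put $F^j=R\otimes_P(t)^j$ and $R_j=R/F^j$. Base change along an $\e{2}$-map is monoidal. Hence $R_j$ is an $\e{1}$-$R$-algebra, and the quotients $F^a/F^b$ with $0\leq b-a\leq j$ are left $R_j$-modules, compatibly with the maps between them. The underlying $E$-module of $\one\otimes_RR_j$ has homotopy $E_*/(f)^j$.

\begin{definition}
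A \emph{trivialization of level $j$} of $L\in\Pic(\C)$ is a class $s\in\pi_0\Gamma(L\otimes R_j)$ that induces an equivalence of right $R_j$-modules $\one\otimes R_j\simeq L\otimes R_j$. We write $U_j\subset\Pic(\C)$ for the subgroup of objects that admit one.
\end{definition}

Such an $s$ gives equivalences $M\simeq\Gamma(L\otimes M)$, naturally in left $R_j$-modules $M$ that are perfect over $R$. By Nakayama's lemma, $s$ is a trivialization as soon as its reduction to level one is.

\begin{lemma}\label{index}
Each $U_j$ has finite index in $\Pic(\C)$. Each $\pi_iR$ is finitely generated over $\Lambda=\Z[[t_1,\dots,t_n]]$.
\end{lemma}

\begin{proof}
Let $Q=\one\otimes R_j$. The group $G_0$ acts trivially on $Q$, and $Q$ is finitely built from $K(n)$, so $Q^{tG_0}=0$ \cite{GS}. Since $Q^{hG_0}$ is an equivariant $E$-module and $E^{t\overline G}=0$, we get $Q^{tG}=0$.

Let $I$ be the fiber of $S^0\to(S^0)^{G_+}$. Then $I^{\otimes d}$ is the corresponding fiber for the $d$-fold join $G^{*d}$, and $Q^{tG}$ is the colimit of the spectra of equivariant maps $I^{\otimes d}\to Q$. So for some $d$ the unit $I^{\otimes d}\to Q$ is null. As $Q$ is an algebra, $I^{\otimes d}\otimes Q\to Q$ is null, and so is $I^{\otimes(d+1)}\otimes Q\to I\otimes Q$.

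Put $Y=G^{*(d+1)}/G$, a finite complex over $BG$. The last nullhomotopy shows that, given a section of $L\otimes Q$ over $Y$, its value at the base point extends to a section over $BG$. Thus $L\in U_j$ as soon as the right $Q$-modules $L\otimes Q$ and $Q$ are equivalent over $Y$. But $BGL_1Q$ has finite homotopy groups, so only finitely many modules $L\otimes Q$ occur over $Y$. This proves the first assertion.

We also see that $R_j=\Gamma(Q)$ is a retract of the spectrum of sections of $Q$ over $G^{*d}/G$, so it has finite homotopy groups. Let $X_l=R/(f_1,\dots,f_l)$, so that $X_n=R_1$. The groups $\pi_iX_l$ are derived $(t)$-complete, and hence are $\Lambda$-modules. Since $\pi_i(X_{l-1})/f_l$ embeds in $\pi_iX_l$, finite generation follows by descending induction and Nakayama's lemma for derived complete modules.
\end{proof}

For $L,M\in\C$ we will use the natural map
\begin{equation}\label{mu}
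\mu_M\colon\Gamma(L)\otimes_R\Gamma(M)\to\Gamma(L\otimes M).
\end{equation}
For the coinduced object $M=\one^{G_+}$, it is the underlying map of the counit $\Gamma(L)\otimes_R\one\to L$.

\begin{lemma}\label{sandwich}
We have $U_1\subset\Pic_{K(n)}(R)\subset\Pic(\C)$.
\end{lemma}

\begin{proof}
Let $X\in\Pic_{K(n)}(R)$. The $E$-module $L_{K(n)}(X\otimes_RE)$ is $K(n)$-locally invertible, hence a suspension of $E$. Its homotopy fixed points are $X$, because tensoring with $X$ preserves limits. This gives the second inclusion.

If $L\in U_1$, then $L\otimes R_1\simeq\one\otimes R_1$, so the cofiber of $\mu_M$ vanishes after tensoring with $R_1$. It is therefore $K(n)$-acyclic, as one checks after the faithful base change $E^{h\overline G}\to E$. Taking $M=L^{-1}$ shows that $\Gamma(L)$ is $K(n)$-locally invertible. Taking $M=\one^{G_+}$ shows that its image in $\Pic(\C)$ is $L$.
\end{proof}

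\subsection{Rigidity}
We need a version of the Artin--Rees lemma.

\begin{lemma}\label{AR}
There is a constant $c$ such that, for $i\in\{-1,-2\}$ and $j\geq c$:
\begin{enumerate}
\item the image of $\pi_iF^j\to\pi_iR$ lies in $(f)^{j-c}\pi_iR$;
\item a class in $\pi_iF^j$ that vanishes in $\pi_iR$ vanishes in $\pi_iF^{j-c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Rees object $\bigoplus_j(t)^j$ is a graded module over $P[z_1,\dots,z_n]$, where $z_l\colon(t)^j\to(t)^{j+1}$ is multiplication by $t_l$. Its quotient by $z_1,\dots,z_n$ is perfect over $P$ in each grading. This quotient vanishes in large gradings, because it is connective and its integral homology is a finitely generated $\Z[t]$-module.

Tensor with $R$ and argue by descending induction as in Lemma~\ref{index}, now with the graded Nakayama lemma. We find that $\bigoplus_j\pi_iF^j$ is finitely generated over the noetherian ring $\Lambda[z]$. This gives (1). For each $a$, the kernels of the maps $\pi_iF^j\to\pi_iF^{\max(j-a,0)}$ form a $\Lambda[z]$-submodule. These submodules increase with $a$ and so stabilize, which gives (2).
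\end{proof}

\begin{proposition}\label{rigid}
If $\pi_{-1}R$ is finite, then $U_j=0$ for $j\gg0$. Hence $\Pic(\C)$ is finite.
\end{proposition}

\begin{proof}
A power of $(f)$ kills $\pi_{-1}R$. By Lemma~\ref{AR}, there is $j_0>c$ such that $\pi_{-1}F^j\to\pi_{-1}F^{j-c}$ is zero for $j\geq j_0$. Let $s$ be a trivialization of $L$ of level $j\geq j_0$. We claim that its reduction to level $j-c$ lifts to level $j+1$.

The obstruction is the image of $\partial s\in\pi_{-1}\Gamma(L\otimes F^j)$ under the maps induced by
\[F^j\to F^j/F^{2j}\to F^j/F^{j+1}\to F^{j-c}/F^{j+1}.\]
The last three terms are $R_j$-modules, so we may use $s$ to remove $L$ from them. Let $o\in\pi_{-1}(F^j/F^{2j})$ be the resulting class. Its boundary in $\pi_{-2}F^{2j}$ vanishes in $\pi_{-2}R$. By Lemma~\ref{AR} it vanishes in $\pi_{-2}F^{2j-c}$, and hence in $\pi_{-2}F^{j+1}$. So the image of $o$ in $\pi_{-1}(F^j/F^{j+1})$ lifts to $\pi_{-1}F^j$, and therefore dies in $\pi_{-1}(F^{j-c}/F^{j+1})$. This proves the claim.

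Starting from $L\in U_{j_0}$, we obtain trivializations $s_j$ for all $j\geq j_0$ such that $s_{j+1}$ and $s_j$ agree at level $j-c$. Their reductions form a compatible system. Since $L\simeq\varprojlim L\otimes R_j$, this system lifts to a map $\one\to L$, which is an equivalence by Nakayama's lemma.
\end{proof}

\subsection{Curves of invertible modules}

\begin{definition}
A \emph{curve} is an object $\LL\in\C$ with an endomorphism $t$ and an equivalence $\LL/t\simeq\one$, such that $\pi_*\LL\cong E_*[[t]]$ as an $E_*[t]$-module. Its \emph{tangent} is the class in $\pi_{-1}R$ of the composite $\LL/t\to\Sigma\LL\to\Sigma\LL/t$.
\end{definition}

If $h\in\pi_0R$ maps into $\fm$, then $\LL_h=\LL/(t-h)$ has underlying module $E$, so it lies in $\Pic(\C)$.

\begin{lemma}\label{tangent}
Every $x\in\pi_{-1}R$ is the tangent of a curve.
\end{lemma}

\begin{proof}
Take $A=E$ in Proposition~\ref{smooth}. The space $\Omega^\infty\Sigma w_m$ classifies free $E[t]/t^m$-modules of rank one that are trivialized modulo $t$. For $m=2$, passing to the underlying extension of $E$ by $E$ gives a $G$-map
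\[\Omega^\infty\Sigma w_2\to\mathrm{Map}_E(E,\Sigma E).\]
It is an equivalence: both sides are connected, and on loop spaces it is $1+ta\mapsto a$. So $x$ defines a homotopy fixed point of $\Omega^\infty\Sigma w_2$. The equivariant section lifts it to $\Omega^\infty\Sigma w_\infty$, and the resulting equivariant $E[[t]]$-module is the desired curve.
\end{proof}

Let $f$ be one of the $f_l$. Choose $e$ so that $f^e$ kills the $f$-power torsion in $\pi_{-1}R$.

\begin{lemma}\label{nontrivial}
Let $\LL$ be a curve with tangent $y$, and let $h=uf^a$ with $u\in(\pi_0R)^\times$ and $a>e$. If $\LL_h\simeq\one$, then $f^ey\in f^{a-e}\pi_{-1}R$.
\end{lemma}

\begin{proof}
The projection $\LL\to\LL_h$ intertwines $t$ with $h$. On cofibers it induces a map $s\colon\one\to\LL_h/h$, which is onto on underlying homotopy groups and is compatible with the boundary maps.

If $\LL_h\simeq\one$, then $s\in\pi_0(R/h)$, and $\partial s\in\pi_{-1}R$ reduces to $\pm ys\in\pi_{-1}(R/h)$. The class $\partial s$ is $f$-power torsion, so $f^e\partial s=0$. This has two consequences. First, $f^eys=0$. Second, the image of $s$ in $\pi_0(R/f^{a-e})$ lifts to some $v\in\pi_0R$. This $v$ is a unit, because its image in $E_0$ is one. Thus $f^ey$ vanishes in $\pi_{-1}(R/f^{a-e})$.
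\end{proof}

\begin{proposition}\label{uncountable}
If $\pi_{-1}R$ is infinite, then $\Pic(\C)$ is uncountable.
\end{proposition}

\begin{proof}
Suppose every $f_l$ acted nilpotently on $\pi_{-1}R$. Then $\pi_{-1}R$ would be a finitely generated abelian group and derived $p$-complete, hence finite. So there are $f=f_l$ and $x\in\pi_{-1}R$ with $f^ex\neq0$. By Krull's intersection theorem, $f^ex\notin f^b\pi_{-1}R$ for some $b\geq1$. Let $\LL$ be a curve with tangent $x$.

For $h\in f^{2b}\pi_0R$, the pair $(\LL\otimes\LL_h^{-1},\,t-h)$ is again a curve. Call its tangent $y_h$. Since $f^{2b}$ acts by zero on $R/f^b$, the endomorphisms $t$ and $t-h$ of $\LL/f^b$ are homotopic. Hence there is an equivalence $\one/f^b\simeq\LL_h/f^b$ that carries multiplication by $x$ to multiplication by $y_h$. As $f^ex$ acts nontrivially, so does $f^ey_h$. Therefore $f^ey_h\notin f^{2b}\pi_{-1}R$.

For a set $S$ of integers $a\geq2b+e$, let $h_S=\sum_{a\in S}f^a$, using the $\Lambda$-module structure. If $S\neq S'$, then $h_{S'}-h_S$ is a unit times $f^a$ for some $a\geq2b+e$. Lemma~\ref{nontrivial}, applied to the curve with tangent $y_{h_S}$, shows that $\LL_{h_{S'}}\otimes\LL_{h_S}^{-1}$ is nontrivial.
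\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Lemmas~\ref{index} and~\ref{sandwich}, $\Pic_{K(n)}(R)$ has finite index in $\Pic(\C)$. Now apply Propositions~\ref{rigid} and~\ref{uncountable}. If the action is faithful, then $\Mod(R)\simeq\C$ by Galois descent. If $G$ is a $p$-group acting trivially, then $\Pic(R)$ has finite index in $\Pic(\C)$ by Proposition~\ref{perfect} below.
\end{proof}

\part{Computations}

\section{Picard groups of cochain algebras}

In this section $G$ acts trivially. Thus $R=E^{BG}$, the category $\C$ consists of local systems of $E$-modules on $BG$, and $\Pic(\C)=\Z/2\times\Tw(G)$. The letter $A$ will denote an abelian subgroup.

\subsection{Which twists come from invertible modules}

\begin{lemma}\label{modp}
Let $G$ be a $p$-group and $H\subset G$. Then $E^{G/H}/p$ lies in the thick subcategory of $\C$ generated by $\one/p$.
\end{lemma}

\begin{proof}
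Suppose first that $H$ is normal of index $p$, and let $\gamma$ generate $G/H$. The fiber of $1-\gamma$ on $E^{G/H}$ is the object of cochains on the unit circle of a character of $G$. By the Thom isomorphism, it is built from two suspensions of $\one$. Since $(1-\gamma)^p$ is divisible by $p$, the map $1-\gamma$ is nilpotent on $E^{G/H}/p$, and the claim follows.

In general, a proper subgroup $H$ lies in a normal subgroup $G'$ of index $p$. Apply the inductive hypothesis to $H\subset G'$, coinduce to $G$, and use the first case.
\end{proof}

\begin{proposition}\label{perfect}
The group $\Pic(E^{BG})$ is contained in $\Z/2\times\Tw^0(G)$, which has finite index in $\Pic(\C)$. If $G$ is a $p$-group, the two are equal.
\end{proposition}

\begin{proof}
Perfect $R$-modules embed in $\C$, and $\Pic(E^{BA})=\Z/2$ \cite[\S4.2]{MS}. This gives the inclusion. The index is finite because each $\Tw(A)$ is finite, by Proposition~\ref{rigid}.

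Now let $G$ be a $p$-group and $L\in\Tw^0(G)$. It suffices to show that the map $\mu_M$ of \eqref{mu} is an equivalence for $M=L^{-1}$ and for $M=E^{G/1}$. We use flag varieties as in \cite{HKR,MNN}. The flag variety $F$ of a faithful complex representation has abelian isotropy, and $\one$ is a retract of $E^F$ by the projective bundle theorem. As $L$ is trivial on each $A$, it follows that $L^{-1}$ lies in the thick subcategory generated by the $E^{G/A}$.

We may therefore assume that $M=E^{G/A}$. Then $\mu_M$ is an equivalence modulo $p$ by Lemma~\ref{modp}, and it remains to treat $\mu_M[1/p]$.

Let $C_0$ be the character ring of \cite{HKR}. It is faithfully flat over $E_0[1/p]$, and $C_0\otimes E^0(BG)$ is the ring of $C_0$-valued class functions on $\Hom(\Z_p^n,G)$. The transfers from abelian subgroups generate the unit ideal of this ring. Dress induction therefore gives
\[\pi_*L^{hG}[1/p]=\varprojlim_{G/A}\pi_*L^{hA}[1/p].\]
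In particular, this group is even.

For $\alpha\colon\Z_p^n\to G$ with image in $A$, let $L_\alpha$ be the base change of $\pi_0L^{hA}$ along the evaluation $E^0(BA)\to C_0$ at $\alpha$. Since $L$ is trivial on $A$, the module $L_\alpha$ is free of rank one and independent of $A$. We obtain
\[C_0\otimes\pi_0L^{hG}=\Big(\prod_\alpha L_\alpha\Big)^G.\]
An element $g$ that centralizes $\alpha$ acts trivially on $L_\alpha$, because we may choose $A$ to contain $g$. So the right side is the product of the $L_\alpha$ over conjugacy classes. Hence $\pi_*L^{hG}[1/p]$ is an invertible $\pi_*R[1/p]$-module, and its base change to $E^*(BA)[1/p]$ is $\pi_*L^{hA}[1/p]$. This says that $\mu_M[1/p]$ is an equivalence.
\end{proof}

Put $g=\tau_{\geq2}\gl_1E$. For any finite group $H$, the group $g^1(BH)$ is the kernel of $\Tw(H)\to\Hom(H,E_0^\times)$. Characters are detected on cyclic subgroups, so
\begin{equation}\label{tw0}
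\Tw^0(G)=\ker\Big(g^1(BG)\to\prod_Ag^1(BA)\Big).
\end{equation}

\subsection{Groups with even Morava $K$-theory}
Our strategy is to resolve $g$, unstably, by copies of $MU$. Call a spectrum \emph{free} if it is the $p$-completion of a sum of spectra $\Sigma^{2j}MU$ with $j\geq1$. In this subsection homology has $\F_p$-coefficients. We use three facts.

\begin{enumerate}
\item[(a)] If $M$ is free, then $H_*(\Omega^\infty M)$ is polynomial on even generators. This is Wilson's theorem \cite{Wilson}, which also gives that $H_*(\Omega^\infty\Sigma^{2j}MU)$ is even for every $j\in\Z$.
\item[(b)] $H_*(\Omega^\infty g)$ is even. Indeed, $\Omega^\infty g$ is a component of $\Omega^\infty E$, which is a retract of $\Omega^\infty(MU\otimes E)$. Every map from a finite spectrum to $E$ factors through a finite spectrum with even cells \cite[Proposition 2.12]{HS}, so Wilson's theorem applies.
\item[(c)] If $H_*(X,X')$ is even and $\pi$ is a derived $p$-complete abelian group, then $H^*(X,X';\pi)$ is even. Indeed, after $p$-completion the integral chains form a sum of even shifts of $\Z$.
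\end{enumerate}

\begin{proposition}\label{resolve}
There is a fiber sequence of spaces $Z\to\Omega^\infty\Sigma^2M\to\Omega^\infty\Sigma^2g$ in which $M$ is free and $Z$ is a retract of $\Omega^\infty M'$ for some free $M'$.
\end{proposition}

\begin{proof}
Let $M$ have one summand $\Sigma^{2j}MU$ for each element of each $\pi_{2j}g$, $j\geq 1$. The wedge of bottom cells maps to $\Omega^\infty\Sigma^2M$ injectively on homology. By (a), (c) and obstruction theory, its tautological map to $\Omega^\infty\Sigma^2g$ extends over $\Omega^\infty\Sigma^2M$. The extension is onto on homotopy groups. So its fiber $Z$ is $3$-connected and $p$-complete, with even homotopy.

By (b) and (c), the double loop map $\Omega^\infty M\to\Omega^\infty g$ has a section as a map of spaces. Thus $H_*(\Omega^2Z)$ is a sub-Hopf algebra of $H_*(\Omega^\infty M)$. It is even and reduced, so by Borel's structure theorem it is a filtered union of polynomial algebras.

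The bar spectral sequence for $H_*(\Omega Z)$ therefore has an exterior $E^2$-term on odd classes of filtration one. It is multiplicative, so it collapses. Hence $H_*(\Omega Z)$ has a multiplicative filtration whose associated graded is exterior on odd classes. It follows that $\mathrm{Tor}^{H_*(\Omega Z)}(\F_p,\F_p)$ is even in total degree, and so $H_*(Z)$ is even.

Consequently $M'=(MU\otimes\Sigma^\infty Z)^\wedge_p$ is free. The map $Z\to\Omega^\infty M'$ is injective on homology. By (a) and (c), the identity of $Z$ extends to a retraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Cthm}(1)]
Suppose that all $K(m)^*(BG)$ are even. By Ravenel, Wilson and Yagita \cite[\S1]{RWY}, the $p$-complete Brown--Peterson cohomology of $BG$ is even and Landweber flat, and in particular torsion-free. The kernel of restriction to the abelian subgroups is torsion \cite[Theorem A]{HKR}, so it is zero.

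A free spectrum is a retract of a product of even suspensions of $BP_p^\wedge$, because $BP$ has finite type and a completed sum of copies of $\Z_p$ is a summand of the product. Hence $M^1(BG)=0$, and $M'^0(BG)\to\prod_AM'^0(BA)$ is injective.

Let $x\in\Tw^0(G)\subset g^1(BG)$. Its image in $[BG,Z]$ is trivial on each $BA$. It is therefore trivial, since $Z$ is a retract of $\Omega^\infty M'$. So $x$ lifts to $M^1(BG)=0$. Thus $\Tw^0(G)=0$, and we conclude by Proposition~\ref{perfect}.
\end{proof}

\subsection{Groups with odd Morava $K$-theory}
An odd class in $K(m)^*(BG)$ might come from even torsion in $E^*(BG)$. We pass to powers of $G$ to deal with this possibility. We use Jeff Smith's idempotents \cite[Appendix C]{Ravenel} in the manner of Kuhn and Lloyd \cite[\S6]{KuhnLloyd}: for every $\rho$ there are an $r$ and an idempotent $\varepsilon\in\Z_{(p)}[\Sigma_r]$ such that, for an even vector space $V$ in characteristic $p$, one has $\varepsilon V^{\otimes r}\neq0$ exactly when $\dim V>\rho$.

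\begin{proof}[Proof of Theorem~\ref{Cthm}(2)]
The $E$-module $X=E^{BG}$ is perfect, and $X^{\otimes r}=E^{BG^r}$. Write $K(\fp)$ for the residue field spectrum of $E$ at a prime $\fp$, with some associative multiplication.

For $\mathfrak q=(p,u_1,\dots,u_{m-1})$, the spectrum $K(\mathfrak q)$ is a sum of even suspensions of $K(m)$. So its norm map $K(\mathfrak q)\otimes BG_+\to K(\mathfrak q)^{BG}$ is an equivalence \cite{GS}. This map factors through $K(\mathfrak q)\otimes_EX$, which therefore has odd homotopy. Hence $X_{\mathfrak q}$ is not a sum of copies of $E_{\mathfrak q}$.

Let $\fp\subset\mathfrak q$ be minimal with this property. Then $\fp\neq\fm$ because $m<n$. Also $\fp\neq0$, because $X$ is generically even, of some rank $\rho$ \cite{HKR}. The $\Z/2$-graded vector space $V=\pi_*(K(\fp)\otimes_EX)$ has Euler characteristic $\rho$ and nonzero odd part. So its even part has dimension greater than $\rho$.

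Let $Y=\varepsilon X_\fp^{\otimes r}$. By the minimality of $\fp$, the module $Y$ vanishes at all smaller primes. So $\pi_0Y$ and $\pi_1Y$ have finite length.

We claim that $Y\neq0$. Filter $V$ by powers of the nilpotent augmentation ideal of $\pi_*\mathrm{End}_E(K(\fp))$. The multiplication of $K(\fp)$ differs from its opposite by Bockstein operations, which raise this filtration. So $\Sigma_r$ acts in the standard way on the associated graded of $V^{\otimes r}$. Thus $\varepsilon V^{\otimes r}\neq0$, as claimed.

By the K\"unneth formula, $Y\otimes Y\neq0$. The ring $(E_0)_\fp$ is regular local, so $Y$ has a finite cell structure. It has equally many even and odd cells, because $Y$ vanishes generically. Therefore $\pi_0(Y\otimes Y)$ and $\pi_1(Y\otimes Y)$ have the same length, and both are nonzero. It follows that $E^1(BG^{2r})_\fp\neq0$, so $E^1(BG^{2r})$ is infinite. Now apply Theorem~\ref{B}.
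\end{proof}

The last sentence of Theorem~\ref{Cthm} follows, since evenness of Morava $K$-theory passes to products.

\subsection{Heights one and two}
Recall that the Bogomolov multiplier $B_0(G)$ is the kernel of $H^3(G,\Z)\to\prod_AH^3(A,\Z)$ \cite{Bogomolov}.

\begin{proof}[Proof of Theorem~\ref{D}(1) and (2)]
The first assertion of the theorem is Proposition~\ref{perfect}. For (1), it suffices by Proposition~\ref{rigid} to show that the finitely generated $E_0$-module $E^1(BG)$ is supported at $\fm$. It is $p$-power torsion by \cite{HKR}, which settles $n=1$.

For $n=2$, Stapleton \cite{Stapleton} constructs a flat $E_0[u_1^{-1}]$-algebra $C_1$ with $C_1/p\neq0$, such that $C_1\otimes E^*(BG)$ is a base change of the $L_{K(1)}E$-cohomology of the centralizers of the $p$-elements of $G$. This is even, since $K(1)^*(BH)$ is even for every finite group $H$. So $E^1(BG)$ vanishes at the prime $(p)$ as well.

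For (2), we compute the twists at height one; compare \cite{Treumann}. Complex line bundles split $\Sigma^2H\Z_p$ off $g$, and the complement is $\Sigma^4ku_p$ by \cite{AP}. Consider the exact sequence
\[ku_p^2(BG)\to H^2(G,\Z_p)\to ku_p^5(BG)\to ku_p^3(BG).\]
The first map is onto, again by line bundles. The last group embeds in $KU_p^1(BG)=0$. Hence $g^1(BG)=H^3(G,\Z_p)$, naturally in $G$, and (2) follows from \eqref{tw0}.
\end{proof}

\subsection{Examples at every height}
The following group is a variant of those of Saltman \cite{Saltman} and Bogomolov \cite{Bogomolov}.

\begin{construction}\label{group}
Let $H$ be the central extension of $(\Z/p^2)^4$ by $\Lambda^2(\F_p^4)/(e_1\wedge e_2+e_3\wedge e_4)$ with cocycle $(v,w)\mapsto\sum_{i<j}v_iw_j\,e_i\wedge e_j$. It has order $p^{13}$, and its commutator map is $v\wedge w$. Let $x_i\in H^1(H,\F_p)$ be the coordinates, and put $\alpha=x_1x_2$.

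The bivector $e_1\wedge e_2+e_3\wedge e_4$ is indecomposable, so every abelian subgroup of $H$ has cyclic image in $\F_p^4$. The $x_i$ lift to $\Z/p^2$ and hence square to zero. So $\alpha$ vanishes on every abelian subgroup.

On the other hand, lifts $a_i\in H$ of the basis satisfy $[a_1,a_2][a_3,a_4]=1$. They define a map from a surface of genus two to $BH$, on which $\alpha$ is nonzero. Hence the Bockstein $\beta\alpha\in H^3(H,\Z)$ is nonzero.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{D}(3)]
Let $\mathbf G[p]=\mathrm{Spec}\,E^0(B\Z/p)$. We use the Ravenel--Wilson calculation in the form of \cite[Theorem 3.4.1]{HL}. It says that the cup product identifies $\mathrm{Spec}\,\pi_0L_{K(n)}(E\otimes K(\Z/p,n)_+)$ with the group scheme of alternating multilinear maps $\mathbf G[p]^n\to\G_m$, which is \'etale of order $p$. After a finite extension of the residue field, this group scheme has a nonidentity section $w$. By \'etaleness and adjunction, $w$ gives a map of spectra $\omega\colon\Sigma^nH\F_p\to\gl_1E$ with
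\[\omega(y_1\cdots y_n)=w\in E^0(B(\Z/p)^n)^\times,\]
where the $y_i$ are the coordinates of $(\Z/p)^n$.

Let $V=(\Z/p)^{n-1}$ and $G=H\times V$. By Construction~\ref{group}, the twist $L=\omega(\alpha y_1\cdots y_{n-1})$ lies in $\Tw^0(G)$. We show that it is nonzero by passing to height one.

Every nonzero $K(1)$-local $\e{\infty}$-ring maps to a height one Lubin--Tate spectrum over an algebraically closed field \cite{BSY}. Choose such a map $L_{K(1)}E\to E'$. The finite free $E'$-algebra $E^{BV}\otimes_EE'$ has one local factor for each $(n-1)$-tuple of points of the \'etale quotient of $\mathbf G[p]$. Choose a factor corresponding to a basis, and map it to another such spectrum $E''$. We obtain an $\e{\infty}$-map $E^{BV}\to E''$. It classifies points $\xi_1,\dots,\xi_{n-1}$ of $\mathbf G[p]$ that lift a basis of the \'etale quotient.

Multiplication by $y_1\cdots y_{n-1}$, followed by $\omega$, gives a map
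\[\omega''\colon\Sigma H\F_p\to\gl_1(E^{BV})\to\gl_1E''.\]
If $L$ were trivial, then the twist $\omega''(\alpha)$ on $BH$ would be trivial.

The unit $\omega''(y_n)\in E''^0(B\Z/p)$ is the character $w(\xi_1,\dots,\xi_{n-1},-)$ of the connected part $\mu_p\subset\mathbf G[p]$. This character is nontrivial. Indeed, $w$ is a nonidentity section at every geometric point, and on the geometric generic fiber the $\xi_i$ and a generator of $\mu_p$ form a basis. The character therefore has nonzero derivative. This means that the composite
\[\Sigma H\F_p\xrightarrow{\omega''}\tau_{\geq2}\gl_1E''\to\Sigma^2H\pi_2E''\]
is a unit multiple of the Bockstein. It carries $\alpha$ to a unit multiple of $\beta\alpha$, which is nonzero because $\pi_2E''$ is faithfully flat over $\Z_p$. So $L\neq0$, and Proposition~\ref{perfect} completes the proof.
\end{proof}

\end{document}
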